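\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Fbar}{\overline{\mathbb F}_5}
\newcommand{\Zi}{\bZ[\sqrt{-1}]}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ra}{\rightarrow}
\newcommand{\dra}{\dashrightarrow}

\title[Undecidability of domination]{Undecidability of domination for algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
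We show that no algorithm decides whether one variety over $\Qbar$
dominates another, even if the source or the target is fixed.
Domination by a product of curves and domination by an abelian
variety are also undecidable.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ and $Y$ be integral varieties over $k=\Qbar$.
One says that $X$ {\em dominates} $Y$ if there is a dominant rational map
$X\dra Y$, or equivalently, if $k(Y)$ embeds in $k(X)$ over $k$.
Allowing complex coefficients changes nothing, as a dominant map over $\bC$
can be spread out and specialized.
Several classical questions ask whether $Y$ is dominated by a variety of a
simple kind. For projective spaces, this is the question of unirationality.
For products of curves, Grothendieck hoped that the answer would always be
positive; Serre found a counterexample \cite{GrSe}, and Schoen gave
Hodge-theoretic obstructions \cite{Sch}.

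Maps given by polynomials of bounded degree can be found by elimination
(see \cite{Tr}), so a search will produce a dominant map whenever one
exists. The problem is to recognize when none exists.
Some neighboring problems are known to be undecidable. These include the
existence of rational sections over a base of dimension at least two, by
Kim--Roush \cite{KR} and Eisentr\"ager \cite{Ei}, and the existence of closed
embeddings of affine varieties \cite{KC}. A survey may be found in \cite{Po}.
These results do not apply to dominant maps. Indeed, the sections of Kim and
Roush exist precisely because certain functions on the total space become
algebraically dependent along them, and a dominant map never has this effect.

We prove that the domination problem is undecidable:

\begin{theo}
\label{theo:main}
There is an integer $N$ such that, for each $n\ge N$, no algorithm decides
any one of the following properties of a smooth projective variety $Y$ of
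dimension $n$ over $\Qbar$:
\begin{enumerate}
\item $Y$ is dominated by $C^n$, where $C$ is any fixed smooth projective
curve of positive genus;
\item $Y$ is dominated by a product of curves;
\item $Y$ is dominated by an abelian variety.
\end{enumerate}
In particular, no algorithm decides whether one finitely generated
extension of $\Qbar$ embeds in another over $\Qbar$.
\end{theo}

It follows that there is no computable bound on the degrees of the
polynomials needed to write down a dominant map. The fixed source may also be
$B\times\bP^n$, for any surface $B$ of general type
(Theorem~\ref{theo:surface}), and one may fix the target instead
(Theorem~\ref{theo:target}). Our method does not cover $C=\bP^1$, that is,
unirationality over $\Qbar$.

\

Theorem~\ref{theo:main} is proved in Sections~\ref{sect:places} to
\ref{sect:examples}. The idea is to replace a system of equations $f=0$ by
congruences $f\equiv 0 \pmod s$ for a valuation, and to express these
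congruences by conic bundles. A solution of the congruences yields a
solution of the equations over the residue field. In the other direction,
one exact solution can be deformed to a {\em dominant} rational family of
solutions of the congruences (Proposition~\ref{prop:bundle}).
Section~\ref{sect:places} collects facts on places and conics, and
Section~\ref{sect:dioph} adapts the construction of Kim and Roush to
projective schemes in mixed characteristic.
The deformation argument occupies Sections~\ref{sect:bounded} and
\ref{sect:bundle}. Section~\ref{sect:limit} explains where the method stops,
and Sections~\ref{sect:surface} and \ref{sect:target} treat the two variants
mentioned above.

\section{Places and conics}
\label{sect:places}

A {\em place} $\wp:L\ra\lambda$ between fields is a homomorphism to
$\lambda$ from a valuation ring of $L$, with kernel the maximal ideal.
The elements of this ring are called {\em finite}.
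Places can be composed, and restricted to subfields. We use two standard
constructions:
\begin{itemize}
\item A place $L\ra\lambda$ has a Gauss extension $L(t)\ra\lambda(t)$,
sending $t$ to $t$.
\item A smooth $L$-point of an integral $L$-variety $Z$ gives a place
$L(Z)\ra L$ which is the identity on $L$. This applies in particular to
finitely generated purely transcendental extensions.
\end{itemize}

For points $\alpha=[\alpha_0:\alpha_1]$ and $\beta=[\beta_0:\beta_1]$ of
$\bP^1$, set
$$
\Gamma(\alpha,\beta)=
\{\alpha_1\beta_1X_0^2=\alpha_0\beta_1X_1^2+\alpha_1\beta_0X_2^2\}
\subset\bP^2 .
$$
These schemes form a projective family over $\bP^1\times\bP^1$. We call all
of them conics, including the degenerate ones.
If $L$ has characteristic different from two and $\alpha,\beta\in L^*$,
then $\Gamma(\alpha,\beta)$ has an $L$-point if and only if the quaternion
class $(\alpha,\beta)\in\Br(L)$ vanishes. The following facts are in
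\cite{GS}:
\begin{itemize}
\item (Tsen) Over the function field of a curve over an algebraically closed
field, every conic has a point.
\item (Witt) For a smooth conic $\Gamma$ over $L$, the kernel of
$\Br(L)\ra\Br(L(\Gamma))$ is generated by the class of $\Gamma$.
\item A nonzero quaternion class remains nonzero in extensions of odd degree.
\item Let $v$ be a discrete valuation of residue characteristic different
from two, with $v(\alpha)=0$. Then $(\alpha,\beta)$ is ramified at $v$ if and
only if $v(\beta)$ is odd and the residue of $\alpha$ is not a square.
Ramified classes are nonzero.
\end{itemize}
The last fact shows that $(\alpha,\beta)\ne0$ whenever $\alpha,\beta$ are
local coordinates at a smooth point of a surface.

Fix indeterminates $a,b$ and write
$$
F=k(a,b),\qquad \cO=\bZ[a,b]_{(5)}\subset F,\qquad \kappa=\Fbar(a,b).
$$
The reduction map $\cO\ra\kappa$ extends to a place $F\ra\kappa$, the Gauss
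extension of a place $k\ra\Fbar$. We have $(a,b)\neq0$ in $\Br(\kappa)$.

\begin{defi}
\label{defi:good}
Let $L\supset F$ be a field with a distinguished element $s\in L^*$.
A place $\wp:L\ra\lambda$, with $\lambda\supset\kappa$, is {\em good} if
\begin{enumerate}
\item it extends the reduction map $\cO\ra\kappa$;
\item $\wp(s)=0$;
\item $(a,b)\ne0$ in $\Br(\lambda)$.
\end{enumerate}
\end{defi}

If $L$ has a good place then $b$ is not a square in $L$.

\section{Diophantine equations on a product of elliptic curves}
\label{sect:dioph}

The encoding in this section is that of Kim and Roush \cite{KR}, \cite{Ei},
which builds on Denef's use of elliptic curves \cite{De2}. We need a version
that is projective and survives reduction modulo $5$.

Fix a recursively enumerable set $S$ of positive integers which is not
recursive. It is Diophantine over $\bZ$ by the theorem of Davis, Putnam,
Robinson and Matiyasevich \cite{Ma}, and $\bZ$ is Diophantine over $\Zi$ by
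a theorem of Denef \cite{De1}. Hence there is a finite system of equations
of the forms
\begin{equation}
\label{eq:system}
z_i=1,\qquad z_i+z_j=z_l,\qquad z_iz_j=z_l,
\end{equation}
such that $S$ is the set of values of $z_0$ on its solutions in $\Zi$.
(The constant $\sqrt{-1}$ can be replaced by an unknown with square $-1$,
because $S$ is fixed by conjugation.)

Let $E$ be the elliptic curve $y^2=x^3-x$ over $\bZ_{(5)}$. We regard $x$
and $y$ as morphisms $E\ra\bP^1$. The endomorphism ring of $E$ over $k$ is
$\Zi$. The same is true over $\Fbar$, where $E$ is ordinary. The ring
$$
\cO_1=\cO\bigl[\sqrt{a^3-a},\sqrt{b^3-b}\,\bigr]
$$
is finite, \'etale and Galois over $\cO$, and there are tautological points
$P_1,P_2\in E(\cO_1)$ with $x$-coordinates $a,b$. For an $\cO$-algebra $L$,
put $L_1=L\otimes_{\cO}\cO_1$. Then $F_1$ and $\kappa_1$ are the function
fields of $E\times E$ over $k$ and $\Fbar$, and $P_1,P_2$ are the two
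projections. Every point $P$ of $E(F_1)$ or $E(\kappa_1)$ is the sum of a
constant point and a unique combination $\mu P_1+\nu P_2$. We write
$$[P]=(\mu,\nu)\in\Zi^2.$$

Consider the following condition on two points $P,Q$ of $E$, which we denote
by $P\parallel Q$: both of the conics
$$
\Gamma\bigl(y(P),y(Q)\bigr),\qquad \Gamma\bigl(y(P),y(Q)-1\bigr)
$$
have a rational point.

\begin{lemm}
\label{lemm:test}
Let $\lambda$ be $\kappa$ or the function field of a smooth conic over
$\kappa$, so that $E(\lambda_1)=E(\kappa_1)$.
\begin{enumerate}
\item If $P,Q\in E(F_1)$ and $\det([P],[Q])=0$, then $P\parallel Q$ over
$F_1$.
\item If $P,Q\in E(\kappa_1)$ and $P\parallel Q$ over $\lambda_1$, then
$\det([P],[Q])=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
In the first case, some nontrivial combination of $P$ and $Q$ is constant.
The image of $(P,Q):E\times E\ra E\times E$ therefore has dimension at most
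one. Both conics are defined over the function field of this image, and
Tsen's theorem applies.

For the second assertion, suppose the determinant is nonzero. Then $(P,Q)$
is an isogeny followed by a translation. It factors as a purely inseparable
isogeny $E\times E\ra A$ followed by a finite \'etale morphism
$A\ra E\times E$. Let $\eta$ be one of the functions $y$, $y-1$, $y(y-1)$.
It has a simple zero on $E$, since $x^3-x$ and $x^3-x-1$ are separable
modulo $5$. Thus $y(P)$ and $\eta(Q)$ are local coordinates at some point of
$A$. The class $(y(P),\eta(Q))$ is therefore nonzero over $\Fbar(A)$, and
also over $\kappa_1$, which is an extension of odd degree. The third of
these classes is the sum of the first two, so the first two generate a group
of order four. By Witt's theorem, they cannot both vanish over $\lambda_1$.
\end{proof}

We define a projective $\cO_1$-scheme $\cV$. For each unknown $z_i$ take two
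points $R_i,R_i'$ of $E$, subject to
\begin{equation}
\label{eq:coding}
R_i\parallel P_1,\qquad R_i'\parallel P_2,\qquad
R_i+R_i'\parallel P_1+P_2 .
\end{equation}
For the three kinds of equations in \eqref{eq:system}, impose respectively
\begin{equation}
\label{eq:relations}
R_i=P_1,\qquad R_i+R_j=R_l,\qquad R_l+R_j'\parallel R_i+P_2 .
\end{equation}
Each condition $P\parallel Q$ is imposed by adjoining a point on each of its
two conics. Thus $\cV$ is closed in a product of copies of $E$ and $\bP^2$.

\begin{lemm}
\label{lemm:coding}
If $m\in S$ then $\cV$ has an $F_1$-point with $R_0=mP_1$.
For $\lambda$ as in Lemma~\ref{lemm:test}, every $\lambda_1$-point of $\cV$
satisfies $[R_0]=(z_0,0)$ with $z_0\in S$.
\end{lemm}

\begin{proof}
Given a solution of \eqref{eq:system} with $z_0=m$, take $R_i=z_iP_1$ and
$R_i'=z_iP_2$, and apply Lemma~\ref{lemm:test}(1). Given a
$\lambda_1$-point, Lemma~\ref{lemm:test}(2) and \eqref{eq:coding} show that
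$[R_i]=(z_i,0)$ and $[R_i']=(0,z_i)$ for some $z_i\in\Zi$. These satisfy
\eqref{eq:system} by \eqref{eq:relations}; the last condition there says
that $(z_l,z_j)$ and $(z_i,1)$ have determinant zero.
\end{proof}

Let $\Res$ denote Weil restriction from $\cO_1$ to $\cO$ \cite[\S7.6]{BLR},
so that $(\Res\cV)(L)=\cV(L_1)$. The Weil restriction of a projective scheme
is projective, being obtained by Galois descent from the product of its four
conjugates.

\begin{prop}
\label{prop:Vm}
There are closed subschemes $V_m\subset\bP^r_{\cO}$, for $m\geq 1$, such that
\begin{enumerate}
\item equations for $V_m$ can be computed from $m$, and their number, their
degrees and $r$ do not depend on $m$;
\item if $m\in S$ then $V_m(F)\neq\emptyset$;
\item if $m\notin S$ then $V_m(\kappa)=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V_m$ be the fiber of $R_0:\Res\cV\ra\Res E$ over the $\cO$-point
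$mP_1$. Lemma~\ref{lemm:coding} gives the last two assertions. For the
first, fix projective embeddings of both schemes and bihomogeneous equations
for the graph of $R_0$. Then substitute homogeneous coordinates of $mP_1$,
scaled to generate the unit ideal of $\cO$.
\end{proof}

\section{Bounded elements}
\label{sect:bounded}

For a field $L\supset F$, let $\Nm(L)$ be the set of nonzero elements of the
form $u^2-au'^2$ with $u,u'\in L$. It is a subgroup of $L^*$ containing the
squares. Define
$$
\Lambda(L)=\{\xi\in L:\ 1+b\xi^2\in\Nm(L)\}.
$$
This set contains $0$. It plays the part of a bounded interval of real
numbers, or of the values of Kochen's operator in a $p$-adic field
\cite{Ko}.

\begin{lemm}
\label{lemm:bounded}
A good place of $L$ is finite on $\Lambda(L)$.
\end{lemm}

\begin{proof}
Suppose $u^2-au'^2-b\xi^2=1$ and $\xi$ is not finite. Divide $u,u',\xi$ by
the one of least valuation and apply the place. We obtain a point of
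$\Gamma(a,b)$ over $\lambda$, contrary to Definition~\ref{defi:good}.
\end{proof}

Points of projective space can be described by bounded coordinates:

\begin{lemm}
\label{lemm:coord}
For each $r\geq1$ there are a closed subscheme $W\subset\bA^e_{\cO}$ and an
$\cO$-morphism $\rho:W\ra\bP^r$ with the following property. If $L\supset F$
is a field in which $b$ is not a square, then $W(L)\subset\Lambda(L)^e$ and
$\rho$ maps $W(L)$ onto $\bP^r(L)$.
\end{lemm}

\begin{proof}
Embed the standard torus of $\bP^r_{\cO}$ in $\prod_{i<j}\bP^1$ by the
functions $X_i/X_j$. Let $G$ be its closure, the permutohedral toric
variety. The local ring at any point of $G$ contains $X_i/X_j$ or $X_j/X_i$
for each pair of indices. By transitivity, there is an index $j$ such that
it contains every $X_i/X_j$. Hence the birational map $G\dra\bP^r$ is a
morphism. It is surjective on $L$-points. Indeed, replacing the vanishing
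coordinates of a point of $\bP^r(L)$ by $\epsilon$ gives an
$L((\epsilon))$-point of the torus, whose limit in $G$ is a lift.

The affine conic $T=\{u^2-b\xi^2=1\}$ over $\cO$ is identified with
$\bP^1\setminus\{bt^2=1\}$ by
\begin{equation}
\label{eq:torus}
u=\frac{1+bt^2}{1-bt^2},\qquad \xi=\frac{2t}{1-bt^2}.
\end{equation}
Since $b$ is not a square in $L$, we have $T(L)=\bP^1(L)$. As $-1$ is a
square, $u$ does not vanish on $T(L)$, so $\xi$ takes values in
$\Lambda(L)$. Now $T$ is a group, and composing $\xi$ with translation by
the point $t=1$ gives the function
$$
\xi'=\frac{2u+(1+b)\xi}{1-b},
$$
which therefore also takes values in $\Lambda(L)$. Since $2/(1-b)$ is a unit
of $\cO$, the pair $(\xi,\xi')$ is a closed embedding of $T$ in
$\bA^2_{\cO}$. Take $W=G\cap\prod_{i<j}T$, with these coordinates.
\end{proof}

The next statement lets us move two bounded elements at once, at prescribed
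relative speeds. It amounts to an explicit unirationality construction for
an intersection of two quadrics of the kind attached to Ch\^atelet surfaces
(cf.\ \cite{CSS}).

\begin{prop}
\label{prop:move}
Let $\xi_1,\xi_2\in\Lambda(L)$ and $c_1,c_2\in L$. Let $L'=L(\sigma,\tau)$
be the field of rational functions in two variables. There is an element
$\delta\in L'$, transcendental over $L$, such that
$$
\xi_1+c_1\delta\in\Lambda(L'),\qquad \xi_2+c_2\delta\in\Lambda(L').
$$
\end{prop}

\begin{proof}
Put $\delta=1/z$. For $j=1,2$ we can write
$$
1+b(\xi_j+c_j/z)^2=\frac{1+b\xi_j^2}{z^2}\,\bigl((z+\mu_j)^2+\nu_j\bigr)
$$
with $\mu_j,\nu_j\in L$. The first factor lies in $\Nm(L')$. It is thus
enough to find $z,u_1,u_2\in L'$, with $z$ transcendental over $L$, such
that
$$
(z+\mu_j)^2+\nu_j=(z+\mu_j-\sigma)^2-au_j^2,\qquad j=1,2.
$$
These equations are equivalent to
\begin{equation}
\label{eq:move}
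2\sigma z=\sigma^2-2\sigma\mu_j-\nu_j-au_j^2,\qquad j=1,2,
\end{equation}
and they give the same value of $z$ exactly when $u_1^2-u_2^2=\gamma$, where
$$
\gamma=\frac{2\sigma(\mu_2-\mu_1)+\nu_2-\nu_1}{a}\in L(\sigma).
$$
Take $u_1=(\tau+\gamma/\tau)/2$ and $u_2=(\tau-\gamma/\tau)/2$, and define
$z$ by \eqref{eq:move}. It has a pole at $\tau=\infty$, so it is
transcendental over $L$.
\end{proof}

\section{Deforming points of conic bundles}
\label{sect:bundle}

Let $K\supset F$ be a field in which $b$ is not a square, let $s\in K^*$,
and let $V\subset\bP^r_{\cO}$ be a closed subscheme. We attach a
$K$-variety $U(V)$ to these data.

With the notation of Lemma~\ref{lemm:coord}, choose polynomials
$$f_1,\ldots,f_q\in\cO[p_1,\ldots,p_e]$$
defining $\rho^{-1}(V)$ in $\bA^e$, and let $d\geq1$ bound their degrees.
For $1\le i\le e$ and $1\le j\le q$, put
\begin{align*}
g_i(p)&=p_i, & \Psi_i(v,w)&=v_i+sw_i,\\
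g_{e+j}(p)&=\frac{f_j(p)}{s}, &
\Psi_{e+j}(v,w)&=\frac{f_j(v+sw)-f_j(v)}{s},
\end{align*}
where $v$ and $w$ are $e$-tuples of variables. Each $\Psi_j$ has
coefficients in the subring $\cO[s]\subset K$, and
\begin{equation}
\label{eq:taylor}
g_j(v+sw)=\Psi_j(v,w)\qquad\text{if } v\in\rho^{-1}(V).
\end{equation}

For each $j=1,\ldots,e+q$, introduce a separate block $\xi^{(j)}$ of $2ed$
variables, consisting of $d$ copies of each $v_i$ and $d$ copies of each
$w_i$. In every monomial of $\Psi_j$, replace a power $v_i^l$ or $w_i^l$ by
the product of the first $l$ copies of that variable. This gives a
polynomial $\Phi_j(\xi^{(j)})$ over $\cO[s]$, of degree at most one in each
variable, which returns $\Psi_j$ when the copies are identified. Set
$$
h_j=g_j(p)-\Phi_j(\xi^{(j)}).
$$
Let $\bA$ be the affine space over $K$ with coordinates
$p,\xi^{(1)},\ldots,\xi^{(e+q)}$. Let $H$ be the list of functions on $\bA$
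consisting of the $h_j$ and of all the variables in the blocks $\xi^{(j)}$.

\begin{defi}
The variety $U(V)\ra\bA$ is defined by the conditions
$$
u_h^2-au_h'^2=1+bh^2\neq0,\qquad h\in H,
$$
with two new variables $u_h,u_h'$ for each $h$.
\end{defi}

None of the polynomials $1+bh^2$ vanishes identically, as $-b$ is not a
square in $K$. Thus $U(V)$ is a fiber product of smooth affine conic bundles
over a dense open subset of $\bA$. It is geometrically integral, of
dimension $e+(e+q)(4ed+1)$, and it becomes rational over $K(\sqrt a)$.
A point of $\bA(L)$ lifts to an $L$-point of $U(V)$ if and only if every
function in $H$ takes its value in $\Lambda(L)$.

\begin{prop}
\label{prop:bundle}
Let $L$ be an extension field of $K$.
\begin{enumerate}
\item If $b$ is not a square in $L$ and $V(L)\ne\emptyset$, then $U(V)$ is
unirational over $L$.
\item If $U(V)$ has an $L$-point and $\wp:L\ra\lambda$ is a good place, then
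$V(\lambda)\neq\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with the second assertion. At an $L$-point, all the functions in
$H$ are finite, by Lemma~\ref{lemm:bounded}. So are the coefficients of the
$\Phi_j$. Hence each $g_j(p)=h_j+\Phi_j(\xi^{(j)})$ is finite. This says
that the $p_i$ are finite, and that
$$
\wp(f_j(p))=\wp(s)\,\wp(g_{e+j}(p))=0 .
$$
Thus $\wp(p)$ is a $\lambda$-point of $\rho^{-1}(V)$, and its image under
$\rho$ lies in $V(\lambda)$.

For the first assertion, Lemma~\ref{lemm:coord} provides a point
$v\in\Lambda(L)^e$ of $\rho^{-1}(V)$. Let $L'=L(t_1,\ldots,t_e)$ be purely
transcendental and put
$$
w_i=\frac{2t_i}{1-bt_i^2},\qquad p=v+sw .
$$
Then $w_i\in\Lambda(L')$ by \eqref{eq:torus}, and $p_1,\ldots,p_e$ are
algebraically independent over $L$. Give each variable in each block
$\xi^{(j)}$ the value $v_i$ or $w_i$ of which it is a copy. By
\eqref{eq:taylor}, all the $h_j$ vanish. We have found a point of $\bA(L')$
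at which every function in $H$ takes its value in $\Lambda(L')$.

We now free the block variables one at a time. Let $\xi$ be a variable in
the block $\xi^{(j)}$. The only members of $H$ that involve it are $\xi$
itself and $h_j$. Since $h_j$ has degree at most one in $\xi$, adding
$\delta$ to the current value of $\xi$ adds $c\delta$ to the current value
of $h_j$, for some $c\in L'$. By Proposition~\ref{prop:move}, we can choose
$\delta\in L'(\sigma,\tau)$, transcendental over $L'$, so that both new
values lie in $\Lambda(L'(\sigma,\tau))$. The other coordinates do not
change. Replace $L'$ by $L'(\sigma,\tau)$ and pass to the next variable.

At the end, $L'$ is still purely transcendental over $L$, and all the
coordinates of our point of $\bA(L')$ are algebraically independent over
$L$. The fiber of $U(V)$ over this point is a product of smooth conics with
$L'$-points, so it is rational over $L'$. Its function field is purely
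transcendental over $L$ and contains the function field of $U(V)_L$.
\end{proof}

\section{Construction of the examples}
\label{sect:examples}

\begin{theo}
\label{theo:sequence}
There is an integer $N_0$ with the following property. Let $K\supset F$ be
finitely generated over $k$, let $s\in K^*$, and suppose that $K$ has a good
place. Then there is a computable sequence of geometrically rational
$K$-varieties $U_m$ of dimension $N_0$ such that
\begin{enumerate}
\item if $m\in S$, there is a dominant rational map $\bP^{N_0}_K\dra U_m$
over $K$;
\item if $m\notin S$, then $U_m(L)=\emptyset$ for every extension $L/K$
which has a good place with values in $\kappa$.
\end{enumerate}
\end{theo}

\begin{proof}
Take $U_m=U(V_m)$, with $V_m$ as in Proposition~\ref{prop:Vm}. To choose the
polynomials $f_j$ uniformly, fix equations for the affine scheme $W$ and
finitely many sections $\theta$ generating $\rho^*\cO_{\bP^r}(-1)$. Fix also
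polynomials representing the functions $\theta\cdot\rho^*X_i$ on $W$. For
each $\theta$, substitute these for the $X_i$ in the equations of $V_m$.
Together with the equations of $W$, the results define $\rho^{-1}(V_m)$.
They are computable from $m$, and $e,q,d$ can be taken independent of $m$,
$K$ and $s$. Hence so is the dimension of $U_m$.

Both assertions now follow from Propositions~\ref{prop:Vm} and
\ref{prop:bundle}. In the first, we restrict a unirational parametrization
to a general linear subspace of dimension $N_0$.
\end{proof}

Let $C$ be a smooth projective curve over $k$ and $t\in k(C)$ a nonconstant
function. Let $K=k(C^3)$, and let $t_1,t_2,t_3\in K$ be the three pullbacks
of $t$. We embed $F$ in $K$ and choose $s$ by putting
\begin{equation}
\label{eq:abs}
a=\frac{t_1-t_3}{t_3^2},\qquad b=\frac{t_2-t_3}{t_3^2},\qquad s=t_3 .
\end{equation}
This choice ensures that good places survive arbitrary coverings of the
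three factors.

\begin{lemm}
\label{lemm:puiseux}
Let $D_i\ra C$, $i=1,2,3$, be finite morphisms of integral curves, and let
$Z$ be an integral $k$-variety. Then the extension
$k(D_1\times D_2\times D_3\times Z)$ of $K$ has a good place with values in
$\kappa$.
\end{lemm}

\begin{proof}
Using a smooth point of $Z$, we reduce to the case where $Z$ is a point. By
Puiseux's theorem, there is an integer $l$ such that each $k(D_i)$ embeds in
$k((t_i^{1/l}))$ over $k(t_i)$. Embed these three fields in $F((\pi))$ by
$$
t_1^{1/l}\mapsto\pi(1+a\pi^l)^{1/l},\qquad
t_2^{1/l}\mapsto\pi(1+b\pi^l)^{1/l},\qquad
t_3^{1/l}\mapsto\pi ,
$$
using the binomial series. We obtain a homomorphism
$$
k(D_1)\otimes_k k(D_2)\otimes_k k(D_3)\ra F((\pi)),
$$
which is injective on $k[t_1,t_2,t_3]$. The source is a domain algebraic
over this subring, so the homomorphism is injective. It extends to an
embedding of $k(D_1\times D_2\times D_3)$. By \eqref{eq:abs}, this embedding
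is the identity on $F$ and sends $s$ to $\pi^l$. Compose it with the
$\pi$-adic place $F((\pi))\ra F$ and the place $F\ra\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Put $N=N_0+3$. Let $C$ have positive genus, and apply
Theorem~\ref{theo:sequence} to $K=k(C^3)$, which has a good place by
Lemma~\ref{lemm:puiseux}. Let $Y_m$ be a smooth projective $k$-variety with
function field $K(U_m\times\bP^{n-N})$; it has dimension $n$. Such a variety
exists by Hironaka's theorem. It can be computed from $m$, for instance by
searching through smooth projective varieties and birational maps.

If $m\in S$ then $Y_m$ is dominated by $C^3\times\bP^{n-3}$, and hence by
$C^n$. This is a product of curves, and it is an abelian variety if $C$ has
genus one.

Conversely, suppose that a variety $X$ dominates $Y_m$. Then we have a
dominant map $\psi:X\dra C^3$, and $U_m$ has a point over the extension
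$k(X)$ of $K$. We show that $m\in S$ in the following two cases.

First, let $C$ have genus at least two and let $X$ be a product of curves,
which we may take smooth and projective. Each of the three components of
$\psi$ is a morphism $X\ra C$ which depends on only one factor of $X$.
Indeed, its composition with an embedding of $C$ in its Jacobian is a sum of
morphisms from the factors. If two summands were nonconstant, $C$ would be
stable under infinitely many translations. Since $\psi$ is dominant, its
three components depend on three distinct factors. Hence
$X=D_1\times D_2\times D_3\times Z$, as in Lemma~\ref{lemm:puiseux}.

Second, let $C$ have genus one and let $X$ be an abelian variety. For
suitable origins, $\psi$ is a surjective homomorphism. By Poincar\'e's
reducibility theorem, there is an isogeny $C^3\times Z\ra X$ whose
composition with $\psi$ is the projection to $C^3$ followed by
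multiplication by a positive integer. Thus $k(X)$ is contained, over $K$, in
a field as in Lemma~\ref{lemm:puiseux}.

In both cases $k(X)$ has a good place with values in $\kappa$, so $m\in S$
by Theorem~\ref{theo:sequence}. An algorithm for any of the three properties
would therefore decide membership in $S$.
\end{proof}

\section{Limitations}
\label{sect:limit}

The integer $N$ depends on the system \eqref{eq:system}. It is very large,
and we have not tried to estimate it. We obtain no information about
surfaces or threefolds.

The hypothesis on the genus of $C$ is what controls the maps to the base.
If $C=\bP^1$ with coordinate $t$, then $K=k(a,b,s)$. The field $K(\sqrt a)$
is purely transcendental over $k$, and $U_m$ is rational over it. Thus
$Y_m$ is unirational for every $m$, and the construction says nothing about
the decidability of unirationality over $k$.

Finally, the base must have dimension at least two, since Tsen's theorem
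leaves no nonsplit conic over the function field of a curve. More
fundamentally, every geometrically rational variety over such a field has a
rational point on a smooth projective model \cite{GHS}.

\section{Fibrations over surfaces}
\label{sect:surface}

Good places are nontrivial on the constants, so $s$ may be a constant. This
allows a base of dimension two.

\begin{theo}
\label{theo:surface}
Let $B$ be an integral $k$-variety of dimension at least two, and let
$K=k(B)$.
\begin{enumerate}
\item No algorithm decides whether a geometrically rational $K$-variety of
dimension $N_0$ is unirational over $K$.
\item If $B$ is of general type and $n\ge N_0$, no algorithm decides whether
a smooth projective variety of dimension $\dim B+n$ is dominated by
$B\times\bP^n$.
\end{enumerate}
\end{theo}

We first produce the place.

\begin{lemm}
\label{lemm:hensel}
There is a $k$-embedding $F\subset K$ such that, with $s=5$, the field $K$
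has a good place with values in $\kappa$.
\end{lemm}

\begin{proof}
Write $K$ as the function field of an irreducible hypersurface
$\Theta(t_1,\ldots,t_l,z)=0$, with $l=\dim B$. After translating and
scaling, we may assume that $\Theta=0$ and $\partial\Theta/\partial z=1$ at
the origin. Fix a place $k\ra\Fbar$ and substitute
$$t_i=5^{2\nu}a_i,\qquad z=5^{\nu}z'.$$
For large $\nu$, the polynomial $5^{-\nu}\Theta$ has finite coefficients and
reduces to $z'$. By Hensel's lemma, it has a root $z'$ in the completion of
$k(a_1,\ldots,a_l)$ for the Gauss valuation. Thus $K$ embeds in this
completion, whose residue field is $\Fbar(a_1,\ldots,a_l)$. Take $a=a_1$ and
$b=a_2$, and compose with a place from the residue field to $\kappa$ which
is the identity on $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:surface}]
Finitely generated purely transcendental extensions of $K$ also have good
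places with values in $\kappa$. By Theorem~\ref{theo:sequence}, $U_m$ is
unirational over $K$ if and only if $m\in S$. This proves the first
assertion.

Let $Y_m$ be a smooth projective model over $k$ of
$K(U_m\times\bP^{n-N_0})$. If $m\in S$, it is dominated by $B\times\bP^n$.
Conversely, consider a dominant map $B\times\bP^n\dra Y_m$. Since $B$ is not
uniruled, its composition with $Y_m\dra B$ factors through a dominant map
$B\dra B$. This map is birational, as a variety of general type has only
finitely many dominant rational self-maps \cite{KO}. Precomposing with its
inverse, we obtain a dominant map over $B$. Hence $U_m$ is unirational over
$K$, and $m\in S$.
\end{proof}

\section{Fixing the target}
\label{sect:target}

The parameter $m$ can be moved from the target to the source.

\begin{theo}
\label{theo:target}
There is a smooth projective variety $Y$ over $\Qbar$ such that no algorithm
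decides whether a smooth projective variety of dimension $\dim Y+1$
dominates $Y$.
\end{theo}

For $m\geq1$, the function $x(mP_1)$ is a nonconstant rational function of
$a$. It lies in $\cO$ and has nonconstant reduction. We record $m$ in the
smooth conic
$$
\Gamma_m=\Gamma\bigl(a-2,\,b-x(mP_1)\bigr)
$$
over $\cO$. Let $\cV'\ra\cV$ be obtained by adjoining a point of the conic
$\Gamma(a-2,\,b-x(R_0))$, and put $V'=\Res\cV'$. This projective
$\cO$-scheme does not depend on $m$.

\begin{lemm}
\label{lemm:target}
Let $\lambda=\kappa(\Gamma_m)$. Then $(a,b)\neq0$ in $\Br(\lambda)$.
If $m\in S$ then $V'(F(\Gamma_m))\neq\emptyset$, and if $m\notin S$ then
$V'(\lambda)=\emptyset$.
\end{lemm}

\begin{proof}
Over $\kappa$, the class of $\Gamma_m$ is ramified along the curve
$b=x(mP_1)$, while $(a,b)$ is not. The first assertion follows from Witt's
theorem. If $m\in S$, Lemma~\ref{lemm:coding} gives an $F_1$-point of $\cV$
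over which the additional conic is $\Gamma_m$. This proves the second
assertion.

Now suppose that $\cV'$ has a $\lambda_1$-point. By
Lemma~\ref{lemm:coding}, $R_0$ is the sum of a constant point and $z_0P_1$,
with $z_0\in S$; in particular $z_0>0$. Regard $\kappa_1$ as the function
field of the second copy of $E$ over the function field $\Fbar(E)$ of the
first. For a nonconstant point $R\in E(\Fbar(E))$, the function $b-x(R)$ has
simple zeros at $R$ and $-R$, a double pole at the origin, and no other
zeros or poles. Moreover, $a-2$ is not a square in $\Fbar(E)$. Hence, among
the closed points of this curve, the class
$$\beta(R)=(a-2,\,b-x(R))\in\Br(\kappa_1)$$
is ramified exactly at $\pm R$. The class $\beta(R_0)$ is thus nonzero, and
it vanishes over $\lambda_1=\kappa_1(\Gamma_m)$. By Witt's theorem,
$\beta(R_0)=\beta(mP_1)$. It follows that $R_0=\pm mP_1$, and so
$m=z_0\in S$.
\end{proof}

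\begin{proof}[Proof of Theorem~\ref{theo:target}]
Let $B$ be a smooth quintic surface over $k$ with no nontrivial
automorphisms \cite{Po2}. Its canonical class is ample, so its only dominant
rational self-map is the identity. Choose $F\subset K=k(B)$ and $s=5$ as in
Lemma~\ref{lemm:hensel}. Let $U=U(V')$ and $l=\dim U$. Let $Y$ and $X_m$ be
smooth projective $k$-varieties with function fields
$$
k(Y)=K(U),\qquad k(X_m)=K(\Gamma_m\times\bP^l).
$$

The field $K(\Gamma_m)$ is obtained from a rational function field $K(t)$ by
adjoining a square root of $(a-2)t^2+b-x(mP_1)$. The reduction of this
polynomial is not a square in $\kappa(t)$. Hence the Gauss extension of the
good place of $K$ extends to a place $K(\Gamma_m)\ra\kappa(\Gamma_m)$, which
is good by Lemma~\ref{lemm:target}. It follows that $k(X_m)$ also has a good
place with values in $\kappa(\Gamma_m)$.

If $m\in S$, then $U$ is unirational over $K(\Gamma_m)$, by
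Lemma~\ref{lemm:target} and Proposition~\ref{prop:bundle}(1). Thus $X_m$
dominates $Y$. Conversely, let $X_m\dra Y$ be dominant. The general fiber of
$X_m\dra B$ is rational, so the composition $X_m\dra Y\dra B$ factors
through a dominant self-map of $B$, which must be the identity. Therefore
$U$ has a point over the extension $k(X_m)$ of $K$.
Proposition~\ref{prop:bundle}(2) gives a point of $V'$ over
$\kappa(\Gamma_m)$, and $m\in S$ by Lemma~\ref{lemm:target}.
\end{proof}

\end{document}
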